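\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Hyperbolic manifolds with non-polyhedral Gromov norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed real hyperbolic manifolds, in every sufficiently large dimension, for which the unit ball of the Gromov norm on second homology is not a polyhedron, or even a semialgebraic set. The proof encodes a tiling problem in a quotient of a Fuchsian building, whose fundamental group is virtually a retract of an arithmetic lattice.
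\end{abstract}

\maketitle

\section{Introduction}
In \cite{Thurston}, Thurston proved that the unit ball of his norm on the second homology of a closed orientable hyperbolic $3$-manifold is a finite-sided polyhedron. By work of Gabai \cite{Gabai}, this norm is one half of the Gromov norm \cite{Gromov}, which makes sense for any space. One is thus led to ask whether Thurston's theorem holds for hyperbolic manifolds of every dimension. There is some evidence in favor: Calegari proved its analogue for graphs of free groups with cyclic edge groups \cite{Cal08}, and the relative version of the norm, stable commutator length, is piecewise linear in free groups \cite{Cal09} and in many graphs of groups \cite{Chen}. The groups in which Zhuang found irrational stable commutator lengths \cite{Zhuang} are far from hyperbolic. We answer the question in the negative.

\begin{theorem}\label{main}
In every sufficiently large dimension there is a closed real hyperbolic manifold $M$ such that the unit ball of the Gromov norm on $H_2(M;\R)$ is not a semialgebraic set. In particular, it is not a polyhedron.
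\end{theorem}

More precisely, every arithmetic hyperbolic manifold of simplest type which is defined over $\Q(\sqrt2)$ and has dimension at least $2^{197}$ has a finite cover with this property. We have not tried to optimize the bound, but our method falls well short of dimension four, and we do not settle the question there.

To prove Theorem \ref{main}, we find a face of the unit ball with a planar projection whose boundary behaves like the graph of $t\log(1/t)$. The logarithm is the radius of a hyperbolic disk as a function of its area. We first produce such a face for a $2$-complex made of right-angled octagons, by arranging that efficient surfaces in the complex obey certain matching rules. We then transport it to a hyperbolic manifold, using the virtual retractions of Bergeron, Haglund and Wise \cite{BHW}.

\vspace{0.3cm}
\section{A non-polyhedrality criterion for the Gromov norm}\label{sec:criterion}
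We begin with an inequality for the Gromov norm of certain $2$-complexes. It rests on the combinatorial Gauss-Bonnet formula, whose use for such estimates goes back at least to \cite{DH}. A relation between Wang tilings of the Euclidean plane and a variant of the Thurston norm was found in \cite{CGG}.

The Gromov norm $\|\alpha\|$ of $\alpha\in H_2(X;\R)$ is the infimum of the $\ell^1$-norms of the singular cycles representing $\alpha$. We put $x(\alpha)=\frac12\|\alpha\|$. For a closed oriented surface $S$, let $\chi_-(S)$ be the sum of $\max(0,-\chi)$ over its components. If $\alpha$ is rational, then
\begin{equation}\label{surfaces}
x(\alpha)=\inf \frac{\chi_-(S)}{m},
\end{equation}
the infimum being over all $m\geq1$ and all maps $S\to X$ representing $m\alpha$; see \cite{BG,scl}.

Let $P\subset\Hy^2$ be the regular right-angled octagon. We orient it, and index its sides cyclically by $I=\Z/8\Z$. For $i\in I$ we write $[i]=\{i-1,i,i+1\}$. Given groups $G_i$, $i\in I$, of the same finite order $q\geq2$, let $\Gamma$ be the quotient of their free product by the relations $[G_i,G_{i+1}]=1$.

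\begin{definition}
Let $\Omega$ be a right $\Gamma$-set on which each $G_i\times G_{i+1}$ acts freely. The associated \textit{octagon complex} of thickness $q$ is the quotient $X$ of $\Omega\times P$ by the identifications $(\omega,p)\sim(\omega g,p)$, where $p$ lies on side $i$ and $g\in G_i$.
\end{definition}

The $2$-cells of $X$, which we simply call cells, are the elements of $\Omega$. The edges of index $i$ are the $G_i$-orbits. For $\Omega=\Gamma$ one obtains a Fuchsian building, which is contractible \cite{Bourdon}. Hence each component of an octagon complex is aspherical, and its fundamental group is the stabilizer in $\Gamma$ of one of its cells. From now on $\Omega$ is finite, and we identify $\alpha\in H_2(X;\R)$ with the cellular cycle $\sum\alpha_\omega\,\omega$ representing it.

A \textit{tiled surface} in $X$ is a closed oriented surface, possibly disconnected, obtained from finitely many copies of $P$ by gluing sides of equal index in pairs via the identity, together with a map to $X$ which is the identity from each copy onto a cell. We call these copies \textit{tiles}. Of two tiles sharing an edge, exactly one is oriented like $P$. If there are $N$ tiles, then there are $4N$ edges and the degrees of the vertices add up to $8N$, so
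\begin{equation}\label{GB}
-\chi(S)=N+\frac14\sum_v(\deg v-4).
\end{equation}

\begin{lemma}\label{tiled}
For every map $S\to X$ from a closed oriented surface there is a homologous tiled surface $S'$, all of whose vertices have degree at least $4$, with $-\chi(S')\leq\chi_-(S)$.
\end{lemma}
\begin{proof}
After a homotopy, finitely many disjoint disks in $S$ are sent to cells by their characteristic maps, and the rest of $S$ is sent to the $1$-skeleton transversely to the midpoints of the edges. The arcs in the preimage of the midpoints pair up the sides of the disks. Let $R$ be the union of the disks with thin bands around these arcs. Each component of $\partial R$ maps to a tree in the $1$-skeleton, so we can cap it off there. The result is homotopic to a tiled surface. It covers each cell with the same degree as $S$ does, so it is homologous to $S$. It is a union of components of the surface obtained from $S$ by surgery along $\partial R$, so $\chi_-$ has not increased.

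Among the tiled surfaces $S'$ homologous to $S$ with $\chi_-(S')\leq\chi_-(S)$, choose one with the fewest tiles. Two tiles sharing an edge cannot map to the same cell. Otherwise the map folds along that edge, and we could push both tiles into the $1$-skeleton and repeat the construction above.

The indices of the edges around a vertex alternate between $i$ and $i+1$, so all degrees are even. At a vertex of degree $2$, the two tiles would map to cells in the same $G_i$-orbit and in the same $G_{i+1}$-orbit, and thus to the same cell. So all degrees are at least $4$, and $\chi_-(S')=-\chi(S')$ by (\ref{GB}).
\end{proof}

The next definition describes locally a disk built up in concentric layers, with a path running outwards to its boundary.

\begin{definition}\label{layering}
A \textit{layering} of $X$ consists of a set of cells $K\subset\Omega$, a function $\sgn\colon K\to\{\pm1\}$, a set of edges called \textit{mirrors}, a set of \textit{marked} edges, and a role for each side of each cell of $K$. The possible roles of side $i$ are \textit{outer}, \textit{inner} and \textit{lateral}, and a lateral side \textit{points to} one of the sides $i\pm1$. We require the following.
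\begin{itemize}
\item[(L1)] A cell of $K$ has either eight outer sides; or one inner side, flanked by two lateral sides, and five outer sides; or two consecutive lateral sides and six outer sides. Each lateral side points to an outer side.
\item[(L2)] For a cell of $K$, either no side is a mirror, or the mirrors are exactly the outer sides. In the second case the cell is called \textit{final}.
\item[(L3)] If two cells share side $i$, and $j=i\pm1$, then their sides of index $j$ are both mirrors or both not mirrors.
\item[(L4)] If two cells of $K$ of opposite signs share an edge which is not a mirror, then this edge is either outer for one and inner for the other, or lateral for both and pointing to the same index.
\item[(L5)] A cell of $K$ with a marked inner side has a marked outer side.
\end{itemize}
A cell of $K$ is \textit{marked} if it has a marked outer side.
\end{definition}

A layering determines three linear functionals on $H_2(X;\R)$:
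\begin{equation*}
\kappa(\alpha)=\sum_{\omega\in K}\sgn(\omega)\alpha_\omega,\qquad
\sigma(\alpha)=\sum_{\omega\text{ marked}}\sgn(\omega)\alpha_\omega,\qquad
\tau(\alpha)=\sum_{\substack{\omega\text{ marked}\\ \text{and final}}}\sgn(\omega)\alpha_\omega .
\end{equation*}
A tile of a tiled surface is \textit{good} if it maps to a cell $\omega\in K$ with degree $\sgn(\omega)$. Good tiles inherit all the terminology of Definition \ref{layering}. Adjacent good tiles have opposite signs, so (L4) applies to them.

\begin{prop}\label{inequality}
Let $X$ be an octagon complex with a layering. For every $\alpha\in H_2(X;\R)$ and every integer $r\geq1$ we have $\kappa(\alpha)\leq x(\alpha)$ and
\begin{equation*}
\sigma(\alpha)\leq r\,\tau(\alpha)+5^{-r}x(\alpha)+C_r\bigl(x(\alpha)-\kappa(\alpha)\bigr),
\end{equation*}
where $C_r=r+12\cdot9^{2r}$.
\end{prop}

\begin{rmk}
Our cells have more outer sides than inner ones. An imbalance of this kind is the classical device for making tiles of a non-amenable space aperiodic \cite{BW}. Here it forces most tiles to lie close to a final one.
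\end{rmk}

\begin{proof}[Proof of Proposition \ref{inequality}]
By continuity we may assume that $\alpha$ is rational. By (\ref{surfaces}) and Lemma \ref{tiled}, it is then enough to prove both inequalities for the class of a tiled surface $S$ with all degrees at least $4$, with $-\chi(S)$ in place of $x(\alpha)$.

Suppose that $S$ has $N$ tiles, of which $B$ are not good. Then $\kappa(S)\leq N-B$, so by (\ref{GB})
\begin{equation*}
D:=-\chi(S)-\kappa(S)\geq B+\frac14\sum_v(\deg v-4)\geq0 .
\end{equation*}
This is the first inequality. Call a tile \textit{defective} if it is not good or has a vertex of degree at least $6$. Since $d\leq3(d-4)$ for $d\geq6$, there are at most $12D$ defective tiles. Call a tile \textit{safe} if no defective tile is within distance $2r$ of it in the dual graph. All but at most $12\cdot9^{2r}D$ tiles are safe.

The \textit{children} of a good tile which is not final are its neighbors across its outer sides. Fix a safe tile $c$, and set $R_0=\{c\}$. If $g<r$, and $R_g$ has been defined and contains no final tile, we let $R_{g+1}$ consist of the children of the tiles of $R_g$, together with the tiles diagonally opposite to a tile of $R_g$ at a vertex between two of its outer sides. The tiles of $R_g$ are within distance $2g$ of $c$, so none of them is defective.

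We claim that any two tiles of $R_g$ are joined by a chain of tiles of $R_g$ in which consecutive ones share a lateral side. This follows by induction on $g$ from two observations, both of which use that the vertices involved have degree $4$.

First, let $i$ and $i+1$ be outer sides of a tile of $R_g$. The child across side $i$ has inner side $i$ by (L4), so its side $i+1$ is lateral by (L1). Likewise side $i$ of the child across side $i+1$ is lateral. These two lateral sides join the two children to the diagonally opposite tile. As the outer sides of a tile are consecutive, this connects all the tiles of $R_{g+1}$ arising from a single tile of $R_g$.

Second, suppose two tiles of $R_g$ share a lateral side $i$. It points to the same index $j=i\pm1$ in both, so side $j$ is outer in both. The two children across these sides share their side $i$, which is lateral because it is next to their inner side. The claim follows.

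If two good tiles share a lateral side pointing to $j$, then (L2) and (L3), applied to side $j$, show that both or neither of them are final. So either all tiles of $R_g$ are final, or none is. We can now count the safe marked tiles $c$, which fall into two classes.

Suppose some $R_g$ with $g<r$ consists of final tiles. By (L4) and (L5), we can start at $c$ and cross a marked outer side $g$ times. We arrive at a marked tile of $R_g$, which is final. We recover $c$ from that tile by crossing the inner side $g$ times. There are at most $\tau(S)+B\leq\tau(S)+D$ good tiles which are marked and final, so this class has at most $r(\tau(S)+D)$ elements.

Otherwise none of $R_0,\dots,R_{r-1}$ contains a final tile. Then there are at least $5^r$ paths which start at $c$ and cross an outer side $r$ times. Since a tile has at most one inner side, such a path, including its starting point, is determined by its last tile. So this class has at most $5^{-r}N\leq5^{-r}(-\chi(S))$ elements.

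Finally, $\sigma(S)$ is at most the number of good marked tiles. Adding the tiles which are not safe to the two classes above gives the second inequality.
\end{proof}

We will use the proposition in the following form.

\begin{cor}\label{criterion}
Let $X$ be an octagon complex with a layering. Suppose there are tiled surfaces $S_k$ in $X$, with all tiles good and all vertices of degree $4$, such that $\tau(S_k)>0$ and $\sigma(S_k)/\tau(S_k)\to\infty$. Then for some component of $X$ the unit ball of the Gromov norm is not semialgebraic.
\end{cor}
\begin{proof}
The norm of $X$ is the sum of the norms of its components, so it suffices to show that $x$ is not a semialgebraic function on $H_2(X;\R)$. For $t>0$ put
\begin{equation*}
f(t)=\sup\{\sigma(\alpha)\ :\ x(\alpha)=\kappa(\alpha)=1,\ \tau(\alpha)\leq t\}.
\end{equation*}
Let $N_k$ be the number of tiles of $S_k$. Then $-\chi(S_k)=N_k=\kappa(S_k)$, so $\alpha_k=[S_k]/N_k$ satisfies $x(\alpha_k)=\kappa(\alpha_k)=1$. Since $\sigma(\alpha_k)\leq1$, the numbers $t_k=\tau(\alpha_k)$ tend to $0$. Thus $f$ is positive, and $f(t_k)/t_k\to\infty$. On the other hand, Proposition \ref{inequality} with $r=\lceil\log_5(1/t)\rceil$ gives
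\begin{equation*}
f(t)\leq t\bigl(\log_5(1/t)+2\bigr)\qquad\text{for }0<t<1.
\end{equation*}

If $x$ were semialgebraic, then so would be $f$, by the Tarski-Seidenberg theorem. Its Puiseux expansion would give $f(t)\sim ct^\rho$ as $t\to0$, for some $c>0$ and $\rho\in\Q$; see \cite{BCR}. The lower bound forces $\rho<1$ and the upper bound forces $\rho\geq1$, a contradiction.
\end{proof}

\vspace{0.3cm}
\section{Octagon complexes in arithmetic hyperbolic manifolds}
Our next task is to pass from octagon complexes to manifolds. We refer to \cite{Morris} for background on arithmetic groups. Throughout, $E=\Q(\sqrt2)\subset\R$ and $\mathcal O=\Z[\sqrt2]$.

\begin{definition}
A quadratic form $h$ in $n+1$ variables over $E$ is \textit{admissible} if it has signature $(n,1)$ and its Galois conjugate is positive definite. The elements of $O(h;\mathcal O)$ preserving a sheet $\Hy^n$ of the hyperboloid $h=-1$ then form a cocompact lattice. A hyperbolic manifold is \textit{of simplest type over $E$} if its fundamental group is commensurable, up to conjugacy, with such a lattice.
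\end{definition}

These manifolds exist in every dimension $n\geq2$, by Selberg's lemma applied to the lattice of the form $-\sqrt2y_0^2+y_1^2+\cdots+y_n^2$. We need the following result of \cite{BHW}, which builds on \cite{Haglund,HW}: \textit{if $\Lambda$ is a cocompact arithmetic lattice of simplest type and $H\leq\Lambda$ is quasiconvex, then some finite-index subgroup of $H$ is a retract of some finite-index subgroup of $\Lambda$.}

Convex cocompact actions of groups like $\Gamma$ on real hyperbolic spaces were constructed by Bourdon \cite{Bourdon2} and Kapovich \cite{Kapovich}. The representation below follows their idea of spreading out the cells around an edge in new directions. What matters to us is that for the octagon it can be taken to be integral.

\begin{theorem}\label{embedding}
Let $X$ be a finite connected octagon complex of thickness $q$, and let $M$ be a hyperbolic manifold of simplest type over $E$ of dimension $n\geq8q-3$. Then for some finite cover $M'$ of $M$ there is an injective linear map $H_2(X;\R)\to H_2(M';\R)$ preserving the Gromov norm.
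\end{theorem}
\begin{proof}
We first construct an integral representation of $\Gamma$. Put $a=2+\sqrt2$ and $b=1+\sqrt2$. In $\R^{2,1}$, with the last coordinate timelike, let $o=(0,0,1)$ and
\begin{equation*}
\nu_i=\bigl(\sqrt a\cos(i\pi/4),\ \sqrt a\sin(i\pi/4),\ -\sqrt b\bigr),\qquad i\in I .
\end{equation*}
These are the inward unit normals of $P$. We have $\langle o,\nu_i\rangle>0$, and $\langle\nu_i,\nu_j\rangle=a\cos((i-j)\pi/4)-b$ equals
\begin{equation}\label{gram}
1,\qquad0,\qquad-1-\sqrt2,\qquad-2-2\sqrt2,\qquad-3-2\sqrt2
\end{equation}
when $i$ and $j$ are at distance $0,1,2,3,4$ respectively. The Gram matrix has rank $3$ and entries in $\mathcal O$. Its Galois conjugate has entries $(2-\sqrt2)\cos(3(i-j)\pi/4)+(\sqrt2-1)$, and is therefore positive semidefinite. So the $\nu_i$ span an admissible quadratic space of dimension $3$ over $E$.

Take the orthogonal sum of this space with one having an orthonormal basis $e_{i,g}$, where $i\in I$ and $g\in G_i\setminus\{1\}$. We get an admissible space $V$ of dimension $8q-5$. Put $e_{i,1}=\nu_i$. For fixed $i$, the vectors $e_{i,g}$ with $g\in G_i$ are an orthonormal basis of a subspace $V_i$. Let $G_i$ permute them by left multiplication and act trivially on $V_i^\perp$. Since $V_i\perp V_{i+1}$, this defines an action of $\Gamma$ on $V$. Every element acts as a product of reflections in vectors $e_{i,g}-e_{i,g'}$, which have square $2$. Hence $\Gamma$ preserves the $\mathcal O$-lattice spanned by all the $e_{i,g}$, and the sheet $\Hy\subset V\otimes_E\R$ of the hyperboloid through $o$.

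Next we show that this action is faithful and convex cocompact. Let
\begin{equation*}
U_i=\{y\in\Hy\ :\ \langle y,\nu_i-e_{i,g}\rangle>0\text{ for all }g\in G_i\setminus\{1\}\},\qquad Z_i=\Hy\setminus U_i .
\end{equation*}
Then $o\in U_i$, the groups $G_{i\pm1}$ preserve $U_i$, and $gU_i\subset Z_i$ for $g\in G_i\setminus\{1\}$. If $j\notin[i]$ and $g,g'\neq1$, then (\ref{gram}) gives
\begin{equation*}
\langle\nu_i-e_{i,g},\,\nu_j-e_{j,g'}\rangle\leq-1-\sqrt2<-2 .
\end{equation*}
The hyperplanes orthogonal to these two vectors are thus at distance at least $d$, where $d>0$ is given by $\cosh d=(1+\sqrt2)/2$. Since the product is negative and the positive half-spaces both contain $o$, the negative half-spaces are disjoint. It follows that $U_i$ contains the open $d$-neighborhood of $Z_j$.

Write a nontrivial $\gamma\in\Gamma$ as $b_1\cdots b_\ell$, with each $b_t$ in one of the groups $G_i\times G_{i+1}$ and $\ell$ minimal. Let $\supp b_t$ be the set of indices of the nontrivial components of $b_t$. Among these factorizations, take one for which $(|\supp b_\ell|,\dots,|\supp b_1|)$ is lexicographically least. Then $\supp b_t\not\subset[j]$ for every $j\in\supp b_{t+1}$, as otherwise the $G_j$-component of $b_{t+1}$ could be moved into $b_t$. Working backwards from $t=\ell$, we find $i_t\in\supp b_t$ with $i_t\notin[i_{t+1}]$.

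We have $b_tU_{i_t}\subset Z_{i_t}$. By downward induction on $t$, the point $b_t\cdots b_\ell\,o$ lies in $Z_{i_t}$, at distance at least $(\ell-t)d$ from $U_{i_t}$. Taking $t=1$, we see that $\gamma o\neq o$ and that these points are at least $(\ell-1)d$ apart. So the action is faithful, and its orbit map is a quasi-isometric embedding.

Now let $h$ be the form defining $M$. It has at least $\dim V+3$ variables, so it represents $V$ at every finite place of $E$. It does so at the two real places because both forms are admissible. By the Hasse-Minkowski theorem, $V$ is an orthogonal summand of $(E^{n+1},h)$; see \cite[\S63, \S66]{OMeara}. Let $\Gamma$ act trivially on its complement. Then $\Gamma$ preserves an $\mathcal O$-lattice in $E^{n+1}$, and the stabilizers of any two such lattices are commensurable. Hence, after conjugating $\pi_1(M)$, a finite-index subgroup of $\pi_1(X)\leq\Gamma$ is a quasiconvex subgroup of $\pi_1(M)$.

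By the result quoted above, there are finite covers $X'\to X$ and $M'\to M$ such that $\pi_1(X')$ is a retract of $\pi_1(M')$. Both spaces are aspherical, and maps do not increase the Gromov norm, so $H_2(X';\R)\to H_2(M';\R)$ is injective and preserves the norm. The same is true of the transfer $H_2(X;\R)\to H_2(X';\R)$ divided by the degree of the cover. The composition is the required map.
\end{proof}

\vspace{0.3cm}
\section{Examples}
It remains to find a complex to which Corollary \ref{criterion} applies. We will put labels on the edges of a fixed finite complex in such a way that every labelling of the tiled plane can be realized in it.

Let $W$ be the group generated by the reflections $s_i$ in the sides of $P$, and for $J\subset I$ let $W_J=\langle s_j:j\in J\rangle$. We identify $w\in W$ with the tile $wP\subset\Hy^2$, and write $\bar w\in\F^I$ for its image in the abelianization. The edges of the tiling line up into geodesics called \textit{walls}. All edges in a wall have the same index $i$, its \textit{type}, and the tiles with a side on the wall form a coset $wW_{[i]}$.

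Let $\mathcal J$ be the collection of the sixteen sets $\{i\}$ and $[i]$. Let $\mathcal T$ be the vector space of all functions $\mathcal J\times\F\times\F\to\F^3$, and put $Q=\F\oplus\mathcal T$. We write an element of $Q^I$ as $z=(\eps_i,T_i)_{i\in I}$. For $J\in\mathcal J$, let $\eps^J$ be obtained from $\eps\in\F^I$ by replacing the coordinates in $J$ with $0$, and define
\begin{equation*}
\lambda_J(z)=\sum_{i\notin J}T_i\bigl(J,\eps^J_{i-1},\eps^J_{i+1}\bigr)\in\F^3 .
\end{equation*}
Note that $\lambda_J(z)$ does not depend on the coordinates of $z$ indexed by $J$.

\begin{lemma}\label{universal}
For each $J\in\mathcal J$, let $f_J\colon W\to\F^3$ be constant on the cosets $wW_J$. Then there is a map $\phi\colon W\to Q^I$ such that, for all $w$, $i$ and $J$:
\begin{enumerate}
\item the $\eps$-part of $\phi(w)$ is $\bar w$;
\item $\phi(w)$ and $\phi(ws_i)$ differ only in the coordinate $i$;
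\item $\lambda_J(\phi(w))=f_J(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use some standard facts about right-angled Coxeter groups \cite{Davis}. Let $|w|$ be the word length, let $\Des(w)=\{i:|ws_i|<|w|\}$ be the set of descents, and let $\Inv(w)$ be the set of walls separating $1$ from $w$. The letters of a reduced word for $w$ correspond to the walls in $\Inv(w)$, and any two reduced words differ by commutations. In particular,
\begin{equation}\label{descents}
\Des(us_j)=\{j\}\cup\bigl(\Des(u)\cap\{j-1,j+1\}\bigr)\qquad\text{if }j\notin\Des(u).
\end{equation}
A \textit{prefix} of $w$ is an element given by an initial segment of some reduced word for $w$.

If $H\in\Inv(w)$ has type $i$, then a shortest prefix $c$ of $w$ with $H\in\Inv(c)$ has $\Des(c)=\{i\}$, and its side $i$ lies on $H$. These two properties determine $c$. Indeed, by (\ref{descents}) the element $cs_i$ has no descent in $[i]$, so it is the shortest element of the coset of tiles along $H$. We write $c=c_H$. Every element with a single descent is of this form. Enumerate the walls in such a way that $|c_H|$ is non-decreasing, and for $w\neq1$ let $H(w)$ be the last wall in $\Inv(w)$.

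We claim that if $H(w)=H$ has type $i$ and $c=c_H$, then
\begin{equation}\label{three}
w\in\{c,\ cs_{i-1},\ cs_{i+1}\}.
\end{equation}
By the choice of $H$, no prefix of $w$ longer than $c$ has a single descent. Suppose $w\neq c$, and extend a reduced word for $c$ to one for $w$. By (\ref{descents}) the next letter is $s_{i\pm1}$, and by symmetry we may take it to be $s_{i+1}$. A further letter would have to be $s_{i+2}$ or $s_{i-1}$, again by (\ref{descents}). In the first case $cs_{i+2}$ is a prefix of $w$, of length $|c|+1$, with the single descent $i+2$. In the second case $(cs_i)s_{i+1}s_{i-1}$ is a prefix of length $|c|+1$. It has the single descent $i-1$, because $\Des((cs_i)s_{i+1})\subset\{i+1,i+2\}$. Both cases are impossible, which proves (\ref{three}).

We look for $\phi$ in the form
\begin{equation*}
\phi(w)_i=\Bigl(\bar w_i,\ \ T^0_i+\sum_{H\in\Inv(w)\text{ of type }i}T_H\Bigr),
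\end{equation*}
with unknowns $T^0_i,T_H\in\mathcal T$. Then (1) and (2) hold. Both sides of (3) are therefore constant on $wW_J$, and we need only satisfy (3) for the pairs $(J,w)$ with $\Des(w)\cap J=\emptyset$. The pairs $(J,1)$ are dealt with by choosing the values $T^0_i(J,0,0)$, since $J\neq I$.

We now choose the $T_H$ in order. Let $H$ have type $i$, and consider the pairs $(J,w)$ with $H(w)=H$ and $\Des(w)\cap J=\emptyset$. By (\ref{three}) we have $i\in\Des(w)$, so $i\notin J$. Equation (3) for such a pair thus prescribes the single value
\begin{equation*}
T_H\bigl(J,\bar w^J_{i-1},\bar w^J_{i+1}\bigr)
\end{equation*}
in terms of data already chosen. Different pairs concern different arguments of $T_H$. To see this, let $(J,w)$ and $(J,w')$ be two of them. By (\ref{three}) we may assume that $w=cs_j$ with $j=i\pm1$. Then $j\in\Des(w)$, so $j\notin J$, while $\bar w_j\neq\bar w'_j$. Hence all these equations can be satisfied at once.
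\end{proof}

We can now define our complex. Let $G_i=Q\oplus\F$, a group of order $q=2^{194}$, and let
\begin{equation*}
\Omega=Q^I\times\F^I\times\F^I,
\end{equation*}
with elements $\omega=(z,\delta,\delta')$. The summand $Q\subset G_i$ acts by translating the coordinate $z_i$. The generator $m_i$ of the other summand switches $\delta_i$ if $\lambda_{[i]}(z)\neq0$, and switches $\delta'_i$ if $\lambda_{[i]}(z)=0$. As $\lambda_{[i]}$ does not depend on $z_{i-1},z_i,z_{i+1}$, this is an action of $G_i$, and the actions of $G_i$ and $G_{i+1}$ commute. The group $G_i\times G_{i+1}$ acts freely, because each of its nontrivial elements translates $(z,\delta+\delta')$ by a nonzero vector. Let $X$ be the resulting octagon complex.

The functions $\lambda_{\{i\}}$ and $\lambda_{[i]}$ are $G_i$-invariant, so they are defined on the edges of index $i$. Write $\lambda_{\{i\}}=(a,b,c)$ for such an edge. We declare it to be a mirror if $\lambda_{[i]}\neq0$, and to be marked if $c=1$. We declare side $i$ of a cell $\omega$ to be
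\begin{itemize}
\item outer, if it is a mirror, or if $a=1$ and $b=\eps_i$;
\item inner, if it is not a mirror, $a=1$ and $b\neq\eps_i$;
\item lateral and pointing to $i+(-1)^b$, if it is not a mirror and $a=0$.
\end{itemize}
Let $K$ be the set of cells with $\delta'=0$ whose sides satisfy (L1), (L2) and (L5), and put
\begin{equation*}
\sgn(\omega)=(-1)^{\sum_i(\eps_i+\delta_i)} .
\end{equation*}
Condition (L3) holds because $\lambda_{[i\pm1]}$ is $G_i$-invariant. For (L4), take two cells of $K$ sharing an edge of index $i$ which is not a mirror. Both have $\delta'=0$, so they differ only in $z_i$. If their signs are opposite, their coordinates $\eps_i$ differ, and (L4) follows. So we have a layering of $X$.

We turn to the surfaces. Let $B_0=P$, and let $B_{g+1}\subset\Hy^2$ be the union of the tiles meeting $B_g$. Suppose inductively that $B_g$ is convex. Then a tile of the next layer meets $B_g$ in exactly one side or in exactly one vertex. In either case it has two sides which touch $B_g$ in just an endpoint, and it shares these with other tiles of its layer. Its remaining five or six sides lie on walls disjoint from $B_g$, since non-adjacent sides of $P$ lie on disjoint walls. These sides form the boundary of $B_{g+1}$, which lies on one side of each such wall and so is convex.

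Fix $k\geq1$. Choose tiles $c_0=P,c_1,\dots,c_k$ such that $c_{g+1}$ is the neighbor of $c_g$ across an edge of $\partial B_g$. We label the walls and edges of $\Hy^2$ by elements of $\F^3$. A wall gets a nonzero label if and only if it contains an edge of $\partial B_k$. An edge of index $i$ in $B_k$ gets a label $(a,b,c)$ subject to the following rules.
\begin{itemize}
\item If it lies in $\partial B_g$ with $g<k$, then $a=1$ and $b=\bar w_i$, where $w$ is the adjacent tile in $B_g$.
\item If it runs from $\partial B_g$ to $\partial B_{g+1}$, then $a=0$, and $i+(-1)^b$ is the type of the wall crossing it at its endpoint on $\partial B_{g+1}$.
\item We have $c=1$ exactly for the edges between $c_g$ and $c_{g+1}$, and for one side of $c_k$ on $\partial B_k$.
\end{itemize}
All other choices are arbitrary. Let $f_{\{i\}}(w)$ be the label of side $i$ of $w$, and let $f_{[i]}(w)$ be the label of the wall containing it. Let $\phi$ be given by Lemma \ref{universal}.

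For every tile $w$ of $B_k$ and every $\delta\in\F^I$, the cell $(\phi(w),\delta,0)$ lies in $K$. Here we use that, by convexity, a wall with nonzero label contains no interior edge of $B_k$. This cell is marked exactly when $w$ is one of $c_0,\dots,c_k$, and it is both marked and final only when $w=c_k$.

Let $S_k$ be the quotient of $B_k\times\F^I$ in which $(p,\delta)$ is identified with $(p,\tilde\delta)$ whenever $p$ lies on an edge of index $i$ in $\partial B_k$ and $\delta,\tilde\delta$ differ only in the coordinate $i$. Since $B_k$ is a right-angled polygon, $S_k$ is a closed surface whose vertices all have degree $4$. Send its tile $(w,\delta)$ to the cell $(\phi(w),\delta,0)$. When we cross an interior edge of $B_k$ of index $i$, this cell changes by an element of $Q\subset G_i$ which switches $\eps_i$. When we cross a boundary edge, it changes by $m_i$, which switches $\delta_i$. So the map $S_k\to X$ is well defined, and adjacent tiles have opposite signs. Orienting each tile according to its sign, we obtain a tiled surface with all tiles good, and
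\begin{equation*}
\sigma(S_k)=2^8(k+1),\qquad\tau(S_k)=2^8 .
\end{equation*}

By Corollary \ref{criterion}, the unit ball of some component $X_0$ of $X$ is not semialgebraic. Let $M$ be of simplest type over $E$, of dimension at least $8q=2^{197}$. By Theorem \ref{embedding}, the unit ball of $X_0$ is a linear section of the unit ball of a finite cover $M'$ of $M$. A linear section of a semialgebraic set is semialgebraic, so the unit ball of $M'$ is not semialgebraic. Theorem \ref{main} follows.

\begin{rmk}
By the transfer, every further finite cover of $M'$ has the same property. So the examples can be chosen orientable and with arbitrarily large injectivity radius. Note also that $X_0$ is a compact locally $\mathrm{CAT}(-1)$ complex of dimension two, and that $\Gamma$ is a right-angled Coxeter group. The theorem of \cite{Cal08} therefore does not extend to two-dimensional virtually special hyperbolic groups.
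\end{rmk}

\section{Conclusion}
Several problems are left open by this construction.
\begin{enumerate}
\item What is the least dimension in which Theorem \ref{main} holds? In particular, is the Gromov norm on $H_2$ of a closed hyperbolic $4$-manifold always polyhedral? Lemma \ref{universal} needs very thick buildings, so a new idea seems necessary.
\item Does the theorem hold for manifolds of simplest type over every totally real field? The field $\Q(\sqrt2)$ enters through the Gram matrix (\ref{gram}), whose entries must be both integral and large enough.
\item Can the Gromov norm on $H_{n-1}$ of a closed hyperbolic $n$-manifold fail to be polyhedral? This is the other natural generalization of the Thurston norm.
\item Which convex sets are projections of faces of the unit ball in $H_2$ of a closed hyperbolic manifold? Lemma \ref{universal} does not depend on the particular rules of Definition \ref{layering}, so one may try other tile sets.
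\end{enumerate}

\vspace{0.3cm}

\end{document}
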